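\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\title[Markov type of Hadamard manifolds]{Markov type and Lipschitz extension\\for Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
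\begin{abstract}
We settle the Riemannian case of a question of Naor, Peres, Schramm, and Sheffield by constructing a Hadamard $4$-manifold of bounded curvature with no nontrivial Markov type. Moreover, some Lipschitz map from a subset of this manifold into Hilbert space has no Lipschitz extension. The dimension is the least possible. The manifold is built by repeated doubling along sparse sets, and the obstruction to extension comes from iterating the Lang--Schroeder inequality. The same iteration shows that Alexandrov spaces of nonnegative curvature satisfy the Markov type $2$ inequality with constant $1$ at all even times.
\end{abstract}
\maketitle

\section{Introduction}
We decide in which dimensions nonpositive sectional curvature forces Markov type $2$. This property says that stationary reversible Markov chains move at most diffusively, and it is the hypothesis on the domain in Ball's Lipschitz extension theorem~\cite{Ball}. It is known to hold for Hadamard manifolds of dimension at most $3$. We prove that it fails from dimension $4$ on, even when the curvature is bounded, and that the conclusion of Ball's theorem fails with it.

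The opposite sign of curvature behaves very differently. There Ohta~\cite{Ohta} proved Markov type $2$ with a universal constant, and we show that at even times the constant is the same as in Hilbert space.

We begin with the definitions.
\begin{definition}
Let $p\ge1$. A metric space $(X,d_X)$ has \emph{Markov type $p$} if there is $C<\infty$ such that every stationary reversible Markov chain $(Z_t)$ on a finite set $V$ and every $f:V\to X$ satisfy
\[
\E d_X(f(Z_t),f(Z_0))^p\le C^p\,t\,\E d_X(f(Z_1),f(Z_0))^p\qquad(t\in\N).
\]
The least such $C$ is denoted by $M_p(X)$. Every metric space has Markov type $1$.
\end{definition}

\begin{definition}
A \emph{Hadamard manifold} is a complete simply connected smooth Riemannian manifold with sectional curvature $K\le0$. A complete geodesic space $X$ is \emph{CBB$(0)$} if every minimizing geodesic $\gamma:[0,1]\to X$, every $w\in X$, and every $s\in[0,1]$ satisfy
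\begin{equation}\label{eq:cbb}
d_X(w,\gamma(s))^2\ge(1-s)d_X(w,\gamma(0))^2+s\,d_X(w,\gamma(1))^2-s(1-s)d_X(\gamma(0),\gamma(1))^2.
\end{equation}
It is \emph{CAT$(0)$} if the opposite inequality always holds, as it does in Hadamard manifolds.
\end{definition}

Naor, Peres, Schramm, and Sheffield~\cite[Theorem 1.7]{NPSS} proved that Hadamard manifolds of pinched negative curvature have Markov type $2$, and they asked whether all CAT$(0)$ spaces do. The cones over expanders studied by Kondo~\cite{Kondo}, following Gromov, give singular counterexamples. These cones cannot be placed inside manifolds, because an argument of Wang~\cite{Wang} shows that expanders do not embed coarsely into any Hadamard manifold. See~\cite{EMN} for both facts.

In the positive direction, J\o rgensen and Lang~\cite{JoL} proved that Hadamard manifolds of dimension at most $3$ have finite Assouad--Nagata dimension. Such spaces have Markov type $2$ by Ding, Lee, and Peres~\cite{DLP}, and Lipschitz maps from their subsets into Banach spaces extend by Lang and Schlichenmaier~\cite[Theorem 1.6]{LSch}. To our knowledge, the following remained open in all higher dimensions.
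\begin{question}[Riemannian case of the question in~\cite{NPSS}]
Does every Hadamard manifold have Markov type $2$? Does every Lipschitz map from a subset of a Hadamard manifold into $\ell_2$ have a Lipschitz extension?
\end{question}

Both answers are negative.
\begin{theorem}\label{thm:main}
For every $d\ge4$ there is a Hadamard manifold $M$ of dimension $d$ with $-1\le K\le0$ such that:
\begin{enumerate}
\item $M$ does not have Markov type $p$ for any $p>1$;
\item there are $A\subseteq M$ and a Lipschitz map $f:A\to\ell_2$ that has no Lipschitz extension to $M$, with values in $\ell_2$ or in any other CBB$(0)$ space containing $f(A)$ isometrically.
\end{enumerate}
\end{theorem}

For CBB$(0)$ spaces, the best known bound was $M_2(X)\le2.08\ldots$, due to Andoni, Naor, and Neiman~\cite{ANN}. Ohta and Pichot~\cite{OP} showed that a geodesic space with $M_2(X)=1$ has nonnegative curvature. The converse was suggested in~\cite{ANN}, and Zolotov~\cite{Zol} verified it for quotients of compact Lie groups. We prove it at even times.
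\begin{theorem}\label{thm:even}
Let $X$ be CBB$(0)$. Every stationary reversible Markov chain $(Z_t)$ on a finite set $V$, every $f:V\to X$, and every even $t$ satisfy
\[
\E d_X(f(Z_t),f(Z_0))^2\le t\,\E d_X(f(Z_1),f(Z_0))^2.
\]
Consequently, $M_2(X)\le(1+\sqrt2)/\sqrt3<1.4$.
\end{theorem}
We do not know whether the constant $1$ is also valid at odd times.

Our proofs have parallels with the argument of Sun and Zhang~\cite{SZ}, which develops Ohta's dyadic lemma~\cite[Lemma 4.1]{Ohta}. They pass from short to long increments through a chain of symmetrizations. Each stage fixes a sparse set, takes two independent copies of the remaining signs, and applies the Lang--Schroeder inequality. In nonnegative curvature, we follow them in iterating this inequality, but move its center to a barycenter at each stage, which gives Theorem~\ref{thm:even}. In nonpositive curvature, we symmetrize the space itself. Each stage doubles a graph along a sparse set and adds one sign to the random walk. The main work is to carry out any number of these doublings inside dimension $4$.

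\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:even}}
After proving Theorem~\ref{thm:even}, we construct for each $n\in\N$ a connected graph $G$ on a cube $\{0,1\}^m$, a stationary reversible walk $(Z_t)$ on $G$, and a map $\iota$ from $G$ into a Hadamard $4$-manifold, such that
\begin{gather}
\|u-v\|_1\le d_G(u,v),\qquad \E\|Z_n-Z_0\|_1\ge2^{-14}n,\label{eq:speed}\\
\kappa\min\{d_G(u,v),n\}\le d(\iota(u),\iota(v))\le d_G(u,v).\label{eq:embed}
\end{gather}
Here $\kappa\in(0,1)$ is a universal constant. Theorem~\ref{thm:main} will follow from these estimates.

\subsection{The upper bound in nonnegative curvature}
The inequality of Lang and Schroeder~\cite{LS} states that
\begin{equation}\label{eq:ls}
\E d_X(Z,Z')^2\le2\E d_X(Z,b)^2
\end{equation}
whenever $X$ is CBB$(0)$, $b\in X$, and $Z,Z'$ are independent, identically distributed, and finitely supported in $X$. We first deduce an approximate form of the reverse variance inequality of Ohta~\cite{Ohta2}. It does not require barycenters to exist.

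\begin{lemma}\label{lem:bary}
Let $Z$ be finitely supported in a CBB$(0)$ space $X$, and put $Q(x)=\E d_X(Z,x)^2$. If $0<\delta<1$ and $Q(b)\le\inf Q+\delta^4$, then
\[
Q(y)\le(1+\delta)\bigl(Q(b)+d_X(b,y)^2\bigr)+\delta\qquad(y\in X).
\]
\end{lemma}
\begin{proof}
Write $|x|=d_X(b,x)$ and $[x,w]=\frac12(|x|^2+|w|^2-d_X(x,w)^2)$. Put $s=\delta^2$, and let $x^s$ be the point at time $s$ on a fixed geodesic from $b$ to $x$. By~\eqref{eq:cbb} and the choice of $b$,
\[
[x^s,w]\le s[x,w],\qquad \E[Z,w]=\tfrac12\bigl(Q(b)+|w|^2-Q(w)\bigr)\le\tfrac12(|w|^2+s^2).
\]
Hence $\E[Z^s,(Z')^s]\le s\,\E[Z,(Z')^s]\le\frac12\delta^6(Q(b)+1)$. By~\eqref{eq:ls}, we have $\iint[x,w]\,d\mu(x)\,d\mu(w)\ge0$ for every finitely supported positive measure $\mu$. Taking the law of $Z^s$ plus a mass $\delta^3$ at $y$ gives
\[
0\le\tfrac12\delta^6(Q(b)+1)+2\delta^5\E[Z,y]+\delta^6|y|^2.
\]
Since $Q(y)=Q(b)+|y|^2-2\E[Z,y]$, the lemma follows.
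\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Put $\cE(t)=\E d_X(f(Z_t),f(Z_0))^2$, and fix $k\in\N$ and $\delta\in(0,1)$. Let $f_0=f$. For $j\ge1$ and $z\in V$, choose $f_j(z)$ to minimize
$x\mapsto\E[d_X(f_{j-1}(Z_1),x)^2\mid Z_0=z]$ up to an error $\delta^4$. Set
\[
v_j=\E d_X(f_{j-1}(Z_1),f_j(Z_0))^2.
\]
The competitor $f(z)$ gives $v_1\le\cE(1)+\delta^4$. The competitor $f_{j-1}(z)$ and reversibility give
\[
v_{j+1}\le\E d_X(f_j(Z_1),f_{j-1}(Z_0))^2+\delta^4=v_j+\delta^4.
\]

Let $a_j=\E d_X(f_j(Z_{k-j}),f_k(Z_0))^2$, so that $a_k=0$. Condition on $Z_0,\ldots,Z_{k-j}$ and apply Lemma~\ref{lem:bary} with $Z=f_{j-1}(Z_{k-j+1})$, $b=f_j(Z_{k-j})$, and $y=f_k(Z_0)$. We obtain
\[
a_{j-1}\le(1+\delta)(v_j+a_j)+\delta\qquad(1\le j\le k).
\]
Thus $a_0\le k\cE(1)+o(1)$ as $\delta\to0$. Given $Z_k$, the variables $Z_0$ and $Z_{2k}$ are independent and identically distributed. Therefore~\eqref{eq:ls}, with $b=f_k(Z_k)$, yields $\cE(2k)\le2a_0$. Letting $\delta\to0$ proves $\cE(2k)\le2k\cE(1)$.

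For odd $t$, the triangle inequality gives $\cE(t)\le(\sqrt{t-1}+1)^2\cE(1)$. Among odd $t$, the ratio $(\sqrt{t-1}+1)/\sqrt t$ is largest at $t=3$.
\end{proof}

\subsection{Doubling graphs}
Fix $n\in\N$. In the graphs below, every vertex has four \emph{slots}, of types $1,2,3,4$. Every edge joins two slots of the same type, and no slot is used twice. An unused slot is a \emph{port}.

\begin{definition}
A nonempty set $W$ of ports of $G$ is \emph{sparse} if distinct ports in $W$ belong to vertices at distance at least $6n$. The \emph{double} of $G$ along $W$ is $G\times\{0,1\}$ with a new edge joining the two copies of each port in $W$. A graph is \emph{admissible} if it arises from a single vertex by finitely many doublings along sparse sets.
\end{definition}

An admissible graph is connected, its vertex set $V$ is a cube $\{0,1\}^m$, and every edge changes one coordinate. Hence $\|u-v\|_1\le d_G(u,v)$. Its girth is at least $12n$, since a cycle through a new edge contains a path between distinct ports of $W$ in each copy of $G$. By greedy coloring, there is $B=B(n)$ such that any set of ports splits into $B$ classes, each sparse or empty.

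Let $Z_0$ be uniform on $V$. At each step, the walk selects one of the four slots at its current vertex uniformly and tosses a fair coin. It moves along the edge in that slot if there is one and the coin shows heads, and otherwise it stays put. This walk is stationary and reversible. The walk on a double of $G$ projects to the walk on $G$.

Graphs of large girth with many walls were constructed by Arzhantseva, Guentner, and \v Spakula~\cite{AGS} using covers. We need a version that uses only doublings.
\begin{lemma}\label{lem:graph}
Some admissible graph satisfies~\eqref{eq:speed}.
\end{lemma}
\begin{proof}
\textbf{Step 1. Linear speed in the graph metric.}
Split the ports of types $1,2,3$ into $B$ classes and double along the largest class. This multiplies the average number of such ports per vertex by at most $1-1/B$. Repeat until this average is at most $1/2$.

We now argue as in Linial, Magen, and Naor~\cite{LMN}. Suppose that $t<n$ and that $Z_t$ has $q$ ports of types $1,2,3$. By the girth bound, all but at most one of its $3-q$ neighbors are farther from $Z_0$. The conditional expected increase of the distance from $Z_0$ is thus at least $(1-q)/8$. By stationarity, $\E d_G(Z_0,Z_n)\ge n/16$. In particular,
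\begin{equation}\label{eq:range}
\E\,\#\{Z_0,\ldots,Z_{n-1}\}\ge n/16.
\end{equation}
By projection, \eqref{eq:range} persists under all further doublings.

\textbf{Step 2. Linear speed in the cube.}
Let $\beta$ be the fraction of vertices whose slot of type $4$ is used. At present $\beta=0$. For a set $W$ of ports, let $R(W)$ be the expected number of distinct ports in $W$ selected during the first $n$ steps.

On its first visit to a vertex, the walk selects type $4$ with probability $1/4$. By~\eqref{eq:range}, it selects on average at least $n/64$ distinct slots of type $4$. It selects a used slot of type $4$ on average $\beta n/4$ times. So if $\beta\le1/32$ and $W_1,\ldots,W_B$ are the classes of ports of type $4$, then $\sum_iR(W_i)\ge n/128$. Since $\sum_i|W_i|\le|V|$, one class $W$ satisfies
\[
R(W)\ge\frac n{256}\Bigl(\frac{|W|}{|V|}+\frac1B\Bigr).
\]

Double along $W$. This increases $\beta$ by $|W|/|V|$. By sparseness, the projected walk selects at most one distinct port of $W$ in $n$ steps, so it selects one with probability $R(W)$. The coins tossed at that port do not affect the projected walk. Hence the new coordinates of $Z_0$ and $Z_n$ differ with probability $R(W)/2$, and $\E\|Z_n-Z_0\|_1$ increases by this amount.

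Repeat as long as $\beta\le1/32$. Each doubling adds at least $n/(512B)$ to a quantity bounded by $n$, so the process stops. At that point $\E\|Z_n-Z_0\|_1\ge\beta n/512\ge2^{-14}n$.
\end{proof}

\subsection{Doubling fillings}
A \emph{right-angled surface} is a compact connected surface $S$ of constant curvature $-k^2<0$, bounded by closed geodesics and by geodesic segments that meet at interior angles $\pi/2$. These geodesics are its \emph{sides}. A nonempty union $W$ of sides is \emph{separated} if any two distinct sides of the universal cover lying over $W$ are at distance at least $6$. The double $S^+$ of $S$ along $W$ is then again right-angled.

We will fill in the apex of the cone over $S$ after thickening the cone by a short interval. Small errors are allowed at this point, and they are removed in Section~\ref{sec:complete}.

For a Riemannian manifold with corners, a \emph{face} is a local boundary hypersurface, and $\nu$ is its outward unit normal. The second fundamental form $\mathrm{II}$ is signed so that convex faces have $\mathrm{II}\ge0$. We call the manifold \emph{$\eta$-convex} if $K\le\eta$, every face has $\mathrm{II}\ge-\eta$, and $\langle\nu,\nu'\rangle\ge-\eta$ wherever two faces meet. We write $\tr_\sigma$ for the trace on a tangent $2$-plane $\sigma$.

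\begin{definition}\label{def:fill}
A right-angled surface $S$ is \emph{fillable} if there is $a>0$ with the following property. For every $\eta>0$ there are a connected $\eta$-convex $4$-manifold $D$, a smooth function $\rho:D\to\R$, and $\varepsilon\in(0,\eta)$ such that:
\begin{enumerate}
\item $D$ consists of a compact part and an end $[1,\infty)\times S\times[0,\varepsilon]$, on which the metric is $dr^2+r^2g_S+d\tau^2$ and $\rho=r^2$;
\item $\tr_\sigma\Hess\rho\ge a$ for all $\sigma$, and $|\nabla\rho|\le1/a$ on the compact part;
\item every loop in the end is contractible in $D$.
\end{enumerate}
\end{definition}

We use the warped products of Bishop and O'Neill~\cite{BO}. A warped product of nonpositively curved manifolds is nonpositively curved if the warping function is convex. For a metric $g_N+P^2dy^2$, where $P>0$ is a function on $N$, the level sets of $y$ are totally geodesic. If $v$ is a function on $N$, then
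\begin{align}
\Hess v&=\Hess_Nv+P\langle\nabla P,\nabla v\rangle\,dy^2,\label{eq:h1}\\
\Hess(P\sin y)&=\sin y\,\bigl(\Hess_NP+P(|\nabla P|^2-1)\,dy^2\bigr).\label{eq:h2}
\end{align}
By~\eqref{eq:h1}, a totally geodesic face of $N$ gives a convex face of the warped product if $\partial_\nu P\ge0$.

\begin{lemma}\label{lem:base}
A right-angled hyperbolic polygon $S$ is fillable.
\end{lemma}
\begin{proof}
Choose a smooth convex $\psi:[0,\infty)\to(0,\infty)$ with $\psi'(0)=0$, with $\psi'>0$ on $(0,\infty)$, and with $\psi(r)=r$ for $r\ge1$. Give $N=[0,\infty)\times S$ the metric $dr^2+\psi^2g_S$. Then $D=N\times[0,\varepsilon]$ is simply connected and $0$-convex.

On $N$ we have $\Hess(r^2)=2dr^2+2r\psi\psi'g_S$, which is positive definite for $r>0$. Let $q$ be the squared distance in $S$ from a fixed point. Its Hessian on $N$ is positive definite on $\ker dr$. Let $\chi(r)$ equal $1$ near $0$ and vanish for $r\ge1$. For small $\delta>0$, the function $\rho=r^2+\delta\chi q$ therefore satisfies $\Hess_N\rho\ge ag_N$ for some $a>0$. Every $2$-plane tangent to $D$ contains a unit vector tangent to $N$. So (2) holds with a constant independent of $\varepsilon$.
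\end{proof}

The next lemma is the key step. We open the interval $[0,\varepsilon]$ into a half-circle around $W$. Its two ends then sweep out the double of $S$, and we keep only a thin slab along this double.
\begin{lemma}\label{lem:double}
If $S$ is fillable and $W$ is separated, then $S^+$ is fillable.
\end{lemma}
\begin{proof}
Fix $\eta>0$. We choose a small $c>0$, then a small $R\in(0,c/10)$, and last a filling of $S$. The letter $C$ denotes constants that depend only on $S$ and $W$.

\textbf{Step 1. A convex function on the cone.}
Put $\theta=d_S(\cdot,W)$. The universal cover of $S$ is a convex subset of the hyperbolic plane with right angles. So the distance in it to a side equals the distance to the complete geodesic containing that side. Since $W$ is separated, $\theta$ is smooth on $\{\theta<3\}$, and there
\[
\Hess_S\theta=k\tanh(k\theta)(g_S-d\theta^2).
\]
Shortest paths from $W$ reach the other sides from inside $S$, so $\partial_\nu\theta\ge0$ on those sides. For some $\theta_0\in(0,1)$, the set $\{\theta\le\theta_0\}$ is a collar $[0,\theta_0]\times W$ with metric $d\theta^2+\cosh^2(k\theta)dz^2$. Within it, $\partial_\nu\theta=0$ on the other sides.

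Choose a smooth nondecreasing $\varphi:[0,\infty)\to[0,2]$ that equals $\sin$ on $[0,1]$, is constant on $[2,\infty)$, and satisfies $\varphi''+\varphi\ge0$. For example, let $\varphi'$ on $[0,2]$ be a regularized maximum of $\cos$ and $0$. Note that $\varphi^2+\varphi'^2$ is nondecreasing.

Let $N=(0,\infty)\times S$ with $g_N=dr^2+r^2g_S$. It has nonpositive curvature and totally geodesic faces, and $\Hess_N(r^2)=2g_N$. Put $\phi=\varphi\circ\theta$ and $\xi=r\phi$. Then
\[
\Hess_N\xi=r(\Hess_S\phi+\phi g_S)\ge0,\qquad|\nabla\xi|^2=\varphi(\theta)^2+\varphi'(\theta)^2\ge1,
\]
and $|\nabla\xi|=1$ where $\theta\le1$. The formula for $\Hess_S\theta$ also gives
\begin{equation}\label{eq:xi}
\Hess_N\xi\le C\xi g_N,\qquad|\nabla\xi|^2-1\le C\xi^2\qquad(1\le r\le2).
\end{equation}

\textbf{Step 2. Opening the interval.}
Rescale a sufficiently accurate filling of $S$ by the factor $R/3$, and multiply its function $\rho$ by $(R/3)^2$. We obtain an $\eta$-convex manifold whose end starts at $r=R/3$ and has thickness $\varepsilon<R$. It still satisfies (2) with the same $a$. Choose a smooth convex $F:\R\to(0,\infty)$ with
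\[
F(t)=\varepsilon/\pi\quad(t\le R),\qquad F(t)=t-2R\quad(t\ge3R).
\]
Write $\tau=\varepsilon y/\pi$ with $y\in[0,\pi]$, and replace the metric on the end by
\[
g=g_N+P^2dy^2,\qquad P=F(\xi).
\]
Nothing changes for $r\le R/2$. On the end, $K\le0$ because $P$ is convex, and the faces are convex and mutually orthogonal. Since $\langle\nabla P,\nabla r\rangle\ge0$, formula~\eqref{eq:h1} gives $\Hess r\ge0$ and $\tr_\sigma\Hess(r^2)\ge2$.

We next define a height function. Let $Y$ be the Hadamard surface $(\R^2,dt^2+F(t)^2dy^2)$. The map $(t,y)\mapsto(t-2R)e^{iy}$ is an isometry from $\{t\ge3R,\ 0\le y\le\pi\}$ onto the closed upper half-plane with the open disc of radius $R$ removed. The horizontal line at height $2R$ is thus a complete geodesic $\ell$ in $Y$. Let $H_Y$ be $2R$ plus the signed distance from $\ell$, taken positive above $\ell$. It is smooth, has gradient of length $1$, and is concave below $\ell$. On the convex set $Y_0=\{t\ge0,\ 0\le y\le\pi\}$ we have
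\begin{equation}\label{eq:HY}
H_Y=F(t)\sin y\quad(t\ge3R),\qquad-3R\le H_Y<2R\quad(t\le3R).
\end{equation}
For the first assertion, the vertical segment to $\ell$ avoids the disc. For the second, the set $Y_0\cap\{t\le3R\}$ lies below $\ell$ and within distance $3R$ of $Y_0\cap\{t=3R\}$. On $\partial Y_0$, the vector $\nabla H_Y$ points along the geodesic to $\ell\subseteq Y_0$. Therefore
\begin{equation}\label{eq:inward}
\partial_\nu H_Y\le0\quad\text{on }\partial Y_0.
\end{equation}

Put $H=H_Y(\xi,y)$ and discard the set $\{H>c\}$. On the new face $\{H=c\}$ we have $\xi>3R$ and $H=P\sin y$, so this face is convex by~\eqref{eq:h2}. It meets only the faces over sides not in $W$, where $\partial_\nu H=\sin y\,\partial_\nu\xi\ge0$. It is transverse to these faces and to their intersections, since $\partial_rH>0$ and $\partial_r$ is tangent to them.

\textbf{Step 3. Passing to a slab.}
Fix a smooth function $\beta(r)$ that equals $-1$ for $r\le1$, equals $1/2$ for $r\ge2$, and has $\beta'>0$ on $(1,2)$. Put $b=c\beta(r)-H$ and discard $\{b>0\}$. By~\eqref{eq:HY}, this removes nothing with $r\le1$. We check the new face $\{b=0\}$ for $1\le r\le2$.

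Where $\xi\ge3R$, we have $P\ge\xi/3$ and $\sin y=H/P$. So~\eqref{eq:h2} and~\eqref{eq:xi} give $\Hess H\le CHg\le Ccg$. Where $\xi\le3R$, the point lies over the collar and $|\nabla\xi|=1$. The chain rule then gives
\[
\Hess H=(\xi,y)^*\Hess_YH_Y+(\partial_tH_Y)\Hess_N\xi\le CRg.
\]
In both cases $|\nabla H|\ge1$. Since $\beta'\ge0$ and $\Hess r\ge0$, we obtain $\Hess b\ge-Ccg$ and $|\nabla b|\ge1-Cc$. Hence $\mathrm{II}\ge-Cc$.

On a face over a side not in $W$, we have $\partial_\nu b=0$ over the collar. Away from the collar, $\xi$ is bounded below, so $|\partial_\nu b|=\sin y\,\partial_\nu\xi\le Cc$. Thus $\{b=0\}$ is almost orthogonal to these faces. On the remaining faces $\{y=0\}$, $\{y=\pi\}$, and $\{\xi=0\}$, we have $\partial_\nu r=0$, so $\partial_\nu b\ge0$ by~\eqref{eq:inward}.

It remains to check transversality where $\{b=0\}$ meets one of these last three faces. At such a point $|H|\le3R$, so $1<r<2$ and $\beta'>0$. We can increase $r$ while keeping $H$ fixed and staying in all the old faces through the point. Indeed, if $\xi\ge3R$ we use $\partial_r$, and otherwise we keep $\xi,z,y$ fixed. The derivative of $b$ in this direction is positive, as required.

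For small $c$, we have therefore constructed an $\eta$-convex manifold with corners up to $r=2$. At $r=2$ it is given by $c/2\le H\le c$.

\textbf{Step 4. The new end.}
Let $\widehat N$ be $N\times(\R/2\pi\Z)$ with the circles over $\{\xi=0\}$ collapsed to points, and put
\[
\hat g=g_N+\xi^2dy^2,\qquad\widehat H=\xi\sin y.
\]
Over the collar,
\[
\hat g=dr^2+r^2\bigl(d\theta^2+\sin^2\theta\,dy^2+\cosh^2(k\theta)\,dz^2\bigr).
\]
So $\hat g$ and $\widehat H$ are smooth. As in Step 2, $\widehat N$ is $0$-convex. It is a cone, so $\Hess(r^2)=2\hat g$. The fixed set of the isometry $y\mapsto-y$ is the hypersurface $N^+=\{\widehat H=0\}$. This is the cone over $S^+$, and $|\nabla\widehat H|=1$ on it.

Extend $\widehat N$ slightly beyond its faces, preserving this symmetry. Let $(x,\tau)$ be Fermi coordinates around $N^+$ over the range $1/2\le r\le6$, with $\tau$ of the same sign as $\widehat H$. Let $e$ denote the signed distance to a face of $\widehat N$, positive outside. By symmetry, the objects
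\[
\hat g,\quad\widehat H,\quad r^2,\quad e
\qquad\text{and}\qquad
g_{N^+}+d\tau^2,\quad\tau,\quad r(x,0)^2,\quad e(x,0)
\]
agree, respectively, to first order along $N^+$. Pass from the first list to the second by convex combinations, using one cutoff function of $r(x,0)$ that changes on $[4,5]$. This defines a metric, functions $H$ and $\rho$, and faces, which we continue by the second list for $r(x,0)\ge5$.

Because the first-order jets agree along $N^+$, the curvature tensor and the Hessians there are the corresponding convex combinations. Hence, at points of $N^+$,
\[
K\le0,\qquad\Hess H=0,\qquad|\nabla H|=1,\qquad\tr_\sigma\Hess\rho\ge2.
\]
At these points the faces are also convex, mutually orthogonal, and orthogonal to $N^+$. By compactness, for small $c$ the part of the slab $\{c/2\le H\le c\}$ beyond $r=2$ is $(\eta/2)$-convex and satisfies $\tr_\sigma\Hess\rho\ge3/2$. For $r(x,0)\ge5$, it is the product of the cone over $S^+$ with $[c/2,c]$. We now fix such a $c<\eta$.

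To join this slab to the manifold of Step 3, use on $2\le r\le3$ the metric $g_N+P^2dy^2$ and the function $H=P\sin y$, where
\[
P=\xi-2R\chi(r)
\]
and $\chi$ equals $1$ near $2$ and $0$ near $3$. As $R\to0$, these converge smoothly to $\hat g$ and $\widehat H$ on $\{\xi\ge c/4\}$. So for small $R$ the resulting manifold $D^+$ is $\eta$-convex. On the newly built part we have $\tr_\sigma\Hess\rho\ge1$, and $|\nabla\rho|\le15$ up to the beginning of the new end. Rescale by $1/5$. Since $\eta$ is arbitrary, conditions (1) and (2) hold for $S^+$ with the constant $\min\{a,1/3\}$.

\textbf{Step 5. Loops.}
We work before the last rescaling. A loop in the new end can be moved into the hypersurface $L=\{H=3c/4,\ r\ge1\}\subseteq D^+$. For small $c$ and $R$, this hypersurface is $C^1$-close to $N^+$, together with its faces and the function $\rho$. So $\rho$ has no critical point on $L$, on its faces, or on their intersections. We can therefore push the loop within $L$ to $r=1$.

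Now decrease $r$, keeping the point of $S$ and $y$ fixed. By~\eqref{eq:HY}, this preserves the condition $H\le c$, so the loop stays in $D^+$. It arrives in the unchanged part of the old end. There it is contractible in the old filling, and hence in the part $r\le R/2$ onto which that filling retracts.
\end{proof}

\subsection{From fillings to Hadamard manifolds}\label{sec:complete}
We remove the errors by a conformal change. Related constructions for exactly convex data appear in~\cite{LySt,PV}. The sectional curvature of $e^{2u}g$ is given by
\begin{equation}\label{eq:conf}
e^{2u}\widetilde K(\sigma)=K(\sigma)-\tr_\sigma\Hess u-|\nabla^\perp u|^2,
\end{equation}
where $\nabla^\perp u$ is the component of $\nabla u$ orthogonal to $\sigma$.

\begin{lemma}\label{lem:complete}
For all $a,L>0$ there are $\lambda,\eta\in(0,1/100)$ with the following property. Let $D$ be a compact connected $\eta$-convex domain with corners in a Riemannian $4$-manifold. Suppose that $\tr_\sigma\Hess\rho\ge a$ and $|\nabla\rho|\le L$ on $D$. Then $D$ has arbitrarily small open neighborhoods carrying a complete metric $e^{2u}g$ of negative curvature, where $u\ge\lambda\rho$, with equality on $D$.
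\end{lemma}
\begin{proof}
Near a point of $D$, write $D=\bigcap_i\{b_i\le0\}$. Here the $b_i$ are the signed distances to the at most four faces through that point. Let $\zeta$ be smooth and convex, zero on $(-\infty,0]$, and positive on $(0,\infty)$. A face contributes nothing to
\[
\Phi=\sum_i\zeta(b_i/\delta)
\]
near points of $D$ not on it. So these local expressions define a smooth function on a compact neighborhood $U_0$ of $D$ that is independent of $\delta>0$.

Shrink $U_0$ so that $K\le2\eta$, $\tr_\sigma\Hess\rho\ge a/2$, and $|\nabla\rho|\le2L$ on it. We may also assume that $\Hess b_i\ge-2\eta g$ and $\langle\nabla b_i,\nabla b_j\rangle\ge-1/10$ for the nonzero terms of $\Phi$. With $\alpha_i=\zeta'(b_i/\delta)/\delta\ge0$, we obtain
\[
|\nabla\Phi|^2\ge\frac{11}{10}\sum_i\alpha_i^2-\frac1{10}\Bigl(\sum_i\alpha_i\Bigr)^2\ge\frac19\Bigl(\sum_i\alpha_i\Bigr)^2,
\qquad\Hess\Phi\ge-6\eta|\nabla\Phi|g.
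\]
Choose $\delta$ so that $\Phi>1$ on $\partial U_0$. On the component of $\{\Phi<1\}$ containing $D$, put $v=-\log(1-\Phi)$ and $u=v+\lambda\rho$. The function $v$ is proper and has bounded gradient for $e^{2u}g$, so this metric is complete.

Since $\Hess v\ge dv^2-6\eta|\nabla v|g$, formula~\eqref{eq:conf} gives
\[
e^{2u}\widetilde K\le2\eta-\frac{\lambda a}2+(12\eta+4\lambda L)|\nabla v|-|\nabla v|^2
\le2\eta-\frac{\lambda a}2+(6\eta+2\lambda L)^2.
\]
This is negative if first $\lambda$ and then $\eta$ are chosen small enough.
\end{proof}

\begin{lemma}\label{lem:embed}
Every admissible graph $G$ has a map into a Hadamard $4$-manifold that satisfies~\eqref{eq:embed}.
\end{lemma}
\begin{proof}
Label four alternate sides of a regular right-angled hyperbolic octagon by $1,2,3,4$. Scale it so that the least distance between two labeled sides is $1/n$. Take one copy, with center $x_v$, for each vertex $v$ of $G$. For each edge, glue the two corresponding labeled sides by the identity. We obtain a right-angled surface $S_G$, whose universal cover is a tree of octagons. Counting the labeled sides crossed by a path gives
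\[
d_G(u,v)/n\le d_{S_G}(x_u,x_v)\le C_0\,d_G(u,v)/n
\]
with a universal $C_0$. The same count and the girth bound show that a sparse set of ports is a separated union of sides. Doubling the graph doubles the surface. By Lemmas~\ref{lem:base} and~\ref{lem:double}, $S_G$ is fillable.

Take a filling with $\eta$ small and cut it off at $r=5$. This adds a convex face orthogonal to the others. Extend the resulting compact manifold $D$, and $\rho$, slightly beyond the faces. The bounds on $\rho$ do not depend on $\eta$, so Lemma~\ref{lem:complete} applies. Choose the neighborhood $U$ so thin that the nearest-point projection onto $D$ is locally $2$-Lipschitz for the original metric. Over the end of $D$ we have $e^u\ge1$, and on the end itself $e^u\le2$.

Put $p_v=(3,x_v,0)$. Adjacent vertices are joined within the end by paths of new length at most $6C_0/n$. Conversely, project to $D$ any path in $U$ from $p_u$ to $p_v$. If the projection stays in $2\le r\le4$, its original length is at least $2d_G(u,v)/n$. Otherwise its part in that region has length at least $2$. So the new length of the path is at least $\min\{d_G(u,v)/n,1\}$.

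By Definition~\ref{def:fill}(3), the resulting map of the graph lifts to the universal cover of $U$, which is a Hadamard manifold. Both bounds hold for the lift. Rescaling gives~\eqref{eq:embed} with $\kappa=1/(6C_0)$.
\end{proof}

We next collect all the examples in one manifold of bounded curvature.
\begin{lemma}\label{lem:glue}
Let $B_1,B_2,\ldots$ be finite subsets of Hadamard $4$-manifolds. There is a Hadamard $4$-manifold with $-1\le K\le0$ that contains rescaled isometric copies $B_j'$ of these sets, with $d(B_i',B_j')\ge\diam B_i'+\diam B_j'$ for $i\ne j$.
\end{lemma}
\begin{proof}
Fix $j$ and write the metric in polar coordinates as $dt^2+g_t$, with $B_j\subseteq\{t\le T\}$. Here $\partial_tg_t>0$. On $[T+1,T+2]$, pass by a monotone cutoff from $g_t$ to $\Lambda^2t^2g_{S^3}$. For large $\Lambda\ge1$ we still have $\partial_tg_t>0$. So $\Hess t\ge0$ and $\tr_\sigma\Hess t>0$ for every $\sigma$.

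Multiply the metric by $e^{2u(t)}$, where $u$ is convex, vanishes for $t\le T$, and has $u'(T+1)$ large. By~\eqref{eq:conf}, the result is a Hadamard manifold. It contains the original ball $\{t\le T\}$ isometrically. For $t\ge T+2$ its metric has the form $ds^2+\psi(s)^2g_{S^3}$ with $\psi'\ge1$. There the sectional curvatures lie between $-\psi''/\psi$ and $-(\psi'^2-1)/\psi^2$.

Rescale so that $K\ge-1$ on $\{t\le T+3\}$. Change $\omega=\psi''/\psi$ beyond $t=T+2$ so that $0\le\omega\le1$ and $\omega=1$ for large $s$. Continue $\psi$ by the equation $\psi''=\omega\psi$. Then $\psi'\ge1$ and $\psi'^2-\psi^2$ is nonincreasing, so $-1\le K\le0$ everywhere. For large $s$, the function $\psi$ differs from some $\sinh(s-s_0)$ by a multiple of $e^{-s}$. Cutting off this difference far away keeps $-2\le K\le0$. The manifold is now isometric, outside a ball, to the complement of a ball in $\mathbb H^4$.

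Delete two open hyperbolic half-spaces whose distances from each other and from that ball exceed $1$ plus the rescaled diameter of $B_j$. For $j=1$ delete only one. What remains is convex and bounded by copies of $\mathbb H^3$. Glue these pieces in a chain along their boundaries. The result is smooth, complete, and simply connected, and every piece is convex in it. A final rescaling gives $-1\le K\le0$.
\end{proof}

\subsection{The main theorem}
The proof of part (2) adapts the net argument of Johnson and Lindenstrauss~\cite{JL}. A H\"older map is Lipschitz on a separated net, and an extension from the net would have to follow the H\"older map too closely.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat $d=4$, since we can take products with $\R^{d-4}$. For each even $h\ge2$, put $n=h^2$ and let $G_n$ be given by Lemma~\ref{lem:graph}. Lemmas~\ref{lem:embed} and~\ref{lem:glue} give a manifold $M$, scales $s_n>0$, and maps $\iota_n:G_n\to M$ such that
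\[
\kappa s_n\min\{d_{G_n}(u,v),n\}\le d_M(\iota_n(u),\iota_n(v))\le s_nd_{G_n}(u,v).
\]
Since $d_{G_n}(Z_0,Z_n)\le n$, it follows from~\eqref{eq:speed} that
\begin{equation}\label{eq:linear}
\E d_M(\iota_n(Z_n),\iota_n(Z_0))\ge2^{-14}\kappa s_nn,\qquad d_M(\iota_n(Z_1),\iota_n(Z_0))\le s_n.
\end{equation}
Therefore $M_p(M)\ge2^{-14}\kappa\,n^{1-1/p}$ for all these $n$. This proves (1).

The kernel $e^{-\|u-v\|_1/n}$ is positive definite on the cube, being a product of positive definite kernels. So there is $\Psi:G_n\to\ell_2$ with
\[
\|\Psi(u)-\Psi(v)\|^2=n\bigl(1-e^{-\|u-v\|_1/n}\bigr)\le\min\{d_{G_n}(u,v),n\}.
\]
Since $1-e^{-x}\ge x/2$ on $[0,1]$, estimate~\eqref{eq:speed} gives $\E\|\Psi(Z_n)-\Psi(Z_0)\|^2\ge2^{-15}n$.

Let $A_n$ be a maximal $h$-separated subset of $G_n$, and translate $\Psi$ so that it vanishes at a point of $A_n$. Define
\[
f(\iota_n(v))=\kappa s_n\sqrt h\,\Psi(v)\qquad(v\in A_n).
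\]
Since $\sqrt{hx}\le x$ for $x\ge h$, this map is $1$-Lipschitz on $\iota_n(A_n)$. By the separation in Lemma~\ref{lem:glue}, it is $1$-Lipschitz on $A=\bigcup_n\iota_n(A_n)$.

Suppose that $\tilde f:M\to X$ is an $L$-Lipschitz extension, where $X\supseteq f(A)$ is CBB$(0)$. Given vertices $u,v$ of $G_n$, choose $u',v'\in A_n$ within distance $h$ of them. Then
\[
\begin{aligned}
\kappa s_n\sqrt h\,\bigl(\|\Psi(u)-\Psi(v)\|-2\sqrt h\bigr)
&\le\|f(\iota_n(u'))-f(\iota_n(v'))\|\\
&\le2Ls_nh+d_X\bigl(\tilde f(\iota_n(u)),\tilde f(\iota_n(v))\bigr).
\end{aligned}
\]
Take $u=Z_0$ and $v=Z_n$. By Theorem~\ref{thm:even}, the last distance has root mean square at most $Ls_n\sqrt n=Ls_nh$. Minkowski's inequality now gives
\[
2^{-8}\kappa s_nh^{3/2}\le(2\kappa+3L)s_nh.
\]
This is impossible for large $h$, which proves (2).
\end{proof}

The following remarks show in what sense Theorem~\ref{thm:main} is sharp.
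\begin{remark}
By the results quoted in the introduction, neither conclusion can hold in dimension at most $3$. By~\cite{NPSS}, conclusion (1) is also impossible if $-1\le K\le-\varepsilon$ for some $\varepsilon>0$. Thus every Hadamard manifold of dimension $d$ has Markov type $2$ if and only if $d\le3$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:even} and~\eqref{eq:linear} show that, for $1/2<\alpha\le1$, any embedding of $(\iota_n(G_n),d_M^\alpha)$ into a CBB$(0)$ space has distortion $\gtrsim n^{\alpha-1/2}$. The threshold $1/2$ is optimal, because the square root of every finite metric embeds almost isometrically into the CBB$(0)$ Wasserstein space $\mathcal P_2(\R^3)$~\cite[Theorem 1]{ANN}.
\end{remark}

\section*{AI Declaration}
This paper was written by an AI system. Its arguments have not been checked by a human referee.

\begin{thebibliography}{99}
\bibitem{ANN} A.~Andoni, A.~Naor, and O.~Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).
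\bibitem{AGS} G.~Arzhantseva, E.~Guentner, and J.~\v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. \textbf{22} (2012).
\bibitem{Ball} K.~Ball, \emph{Markov chains, Riesz transforms and Lipschitz maps}, Geom. Funct. Anal. \textbf{2} (1992).
\bibitem{BO} R.~L.~Bishop and B.~O'Neill, \emph{Manifolds of negative curvature}, Trans. Amer. Math. Soc. \textbf{145} (1969).
\bibitem{DLP} J.~Ding, J.~R.~Lee, and Y.~Peres, \emph{Markov type and threshold embeddings}, Geom. Funct. Anal. \textbf{23} (2013).
\bibitem{EMN} A.~Eskenazis, M.~Mendel, and A.~Naor, \emph{Nonpositive curvature is not coarsely universal}, Invent. Math. \textbf{217} (2019).
\bibitem{JL} W.~B.~Johnson and J.~Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26} (1984).
\bibitem{JoL} M.~J\o rgensen and U.~Lang, \emph{Geodesic spaces of low Nagata dimension}, Ann. Fenn. Math. \textbf{47} (2022).
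\bibitem{Kondo} T.~Kondo, \emph{CAT$(0)$ spaces and expanders}, Math. Z. \textbf{271} (2012).
\bibitem{LSch} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).
\bibitem{LS} U.~Lang and V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. \textbf{7} (1997).
\bibitem{LMN} N.~Linial, A.~Magen, and A.~Naor, \emph{Girth and Euclidean distortion}, Geom. Funct. Anal. \textbf{12} (2002).
\bibitem{LySt} A.~Lytchak and S.~Stadler, \emph{Conformal deformations of CAT$(0)$ spaces}, Math. Ann. \textbf{373} (2019).
\bibitem{NPSS} A.~Naor, Y.~Peres, O.~Schramm, and S.~Sheffield, \emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces}, Duke Math. J. \textbf{134} (2006).
\bibitem{Ohta} S.~Ohta, \emph{Markov type of Alexandrov spaces of non-negative curvature}, Mathematika \textbf{55} (2009).
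\bibitem{Ohta2} S.~Ohta, \emph{Barycenters in Alexandrov spaces of curvature bounded below}, Adv. Geom. \textbf{12} (2012).
\bibitem{OP} S.~Ohta and M.~Pichot, \emph{A note on Markov type constants}, Arch. Math. \textbf{92} (2009).
\bibitem{PV} S.~Pigola and G.~Veronelli, \emph{The smooth Riemannian extension problem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{20} (2020).
\bibitem{SZ} L.~Sun and Y.~Zhang, \emph{The linear scale in metric cotype for Alexandrov spaces of nonnegative curvature}, arXiv:2609.08754.
\bibitem{Wang} M.-T.~Wang, \emph{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. \textbf{50} (1998).
\bibitem{Zol} V.~Zolotov, \emph{Finite flat spaces}, arXiv:1712.08177.
\end{thebibliography}
\end{document}
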